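\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\Cr}{\mathrm C}
\newcommand{\PC}{\mathrm{PC}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Polynomial-like maps: Zariski closure of the Julia set\\ and speed of equidistribution}
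\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine which polynomial-like maps have a PLB equilibrium measure, and we prove quantitative equidistribution for all polynomial-like maps. The following theorem summarizes the results.

\smallskip
{\it Let $V$ be a connected Stein manifold, $U\Subset V$ an open set and $f:U\to V$ a proper holomorphic map of degree $d\ge2$. Let $\K$ be its filled Julia set and $\mu$ its equilibrium measure. There is $\lambda<1$ such that the following hold.
\begin{enumerate}
\item[{\rm 1.}] The p.s.h.\ functions on $V$ are $\mu$-integrable ($\mu$ is PLB) if and only if $\K$ lies in no proper analytic subset of $V$.
\item[{\rm 2.}] The smallest analytic set containing $\K$ is always a normally repelling submanifold. On it, $\mu$ is PLB and even moderate.
\item[{\rm 3.}] There is a proper analytic set $\E_0$, with images $\E_n=f^n(\E_0)$, such that $\mu_n^a:=d^{-n}(f^n)^*\delta_a$ tends to $\mu$ exactly when $a\notin\E:=\bigcup\E_n$. Locally uniformly in $a$,
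$$|\la\mu^a_n-\mu,\varphi\ra|\le C\lambda^n\Big(1+\log^+\frac1{\dist(a,\E_n)}\Big)\|\varphi\|_{\mathcal C^2}.$$
\item[{\rm 4.}] The map $f^n$ has $d^n(1+O(\lambda^n))$ fixed points. These points, and also the repelling ones in the support of $\mu$, equidistribute to $\mu$ with speed $\lambda^n$.
\end{enumerate}}
Statement 3 cannot be simplified. Even when $\mu$ is PLB, the set $\E$ can be Zariski dense and the convergence outside $\E$ can be arbitrarily slow.
\end{abstract}

\noindent{\bf Keywords:} polynomial-like map, equilibrium measure, Lelong number, exceptional set, periodic point.\\
{\bf Mathematics classification:} 37F80, 32H50, 32U25.

\section{Introduction}

For an endomorphism of $\PP^k$, the repelling periodic points and the preimages of a non-exceptional point are equidistributed with respect to one measure. This is due to Lyubich \cite{Ly} and Freire--Lopes--Ma\~n\'e \cite{FLM} for $k=1$, and to Briend--Duval \cite{BD1,BD2} in higher dimension. Exponential rates were obtained by Dinh--Sibony \cite{DS3} for preimages and by de Th\'elin--Dinh--Kaufmann \cite{DDK} for periodic points.

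Polynomial-like maps, introduced in one variable by Douady--Hubbard \cite{DH}, form a much less rigid class. In any dimension, Dinh and Sibony \cite{DS1} constructed their equilibrium measure $\mu$. The finer part of their main theorem (positive exponents, exponential mixing, exceptional set, periodic points) assumes that $\mu$ is PLB. This condition is equivalent to a gap between dynamical degrees, called large topological degree \cite{DS2}. It is open under perturbation, it fails for $(z,w)\mapsto(2z,w^2)$, and it is also assumed in later work such as \cite{BBR,BH}. Under this condition, an exponential rate for preimages is known outside a pluripolar set \cite{BBR}. We do not know of an earlier rate for periodic points, even under this condition.

Our first purpose is to show that the PLB condition fails only for the obvious reason, namely that a non-zero holomorphic function vanishes on $\K$. In Section 3.2 we prove that the Zariski closure $Y$ of the support of $\mu$ is smooth, contains $\K$, and attracts backward orbits exponentially fast. In Section 3.3 we prove that $\mu$ is PLB on $Y$. The idea is that, otherwise, some p.s.h.\ function on $Y$ would have positive Lelong numbers on a set of positive measure, and Siu's theorem would give a smaller analytic set carrying $\mu$. Every polynomial-like map is thus a normally repelling extension of one with a PLB measure. Section 3.4 carries the estimates from $Y$ to $V$. Exponential mixing and positivity of the exponents come out as by-products.

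Our second purpose is to obtain rates, with no hypothesis on $f$. Section 3.5 treats the preimages of every point. Section 3.6 counts and equidistributes the periodic points, without any convexity or contractibility assumption on $V$.

One would like to go further and have an analytic exceptional set, with an exponential rate at every point outside it. Analyticity is asserted for PLB measures in the November 2002 version of \cite{DS1}. Later accounts only describe $\E$ as the orbit of an analytic set, and \cite{BBR} notes that this orbit is not a priori analytic. Section 3.7 shows that both wishes are false, for a map of degree 3 onto the bidisc whose measure is PLB.

Several ideas are borrowed. The use of the maximum principle for direct images of p.s.h.\ functions comes from \cite{DS1}. The counting of inverse branches goes back to \cite{Ly,BD2}. For periodic points we follow the plan of \cite{DDK}: use exponentially small cells and discard those near the postcritical set. Cutting the branches at time $n/2$ is also done in \cite{Bal}. Deducing H\"older regularity of a measure from exponentially good approximations with exponentially bounded densities is a standard device, see \cite{DS2,BH}. The smoothness of $Y$ is in the spirit of Kunz's regularity criterion \cite{Ku}, and Section 3.5 adapts the usual renewal argument for Markov chains.

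\section{Plurisubharmonic functions}

This section collects the non-dynamical tools; see \cite{De,Ho} and the appendix of \cite{DS2}. Here $W$ is an open subset of a closed submanifold of $\C^N$ of pure dimension $s$. Distances are Euclidean and $B(a,r):=\{x\in W,\ |x-a|<r\}$. If $a$ stays in a compact set and $r$ is small, these balls are simply connected and uniformly comparable to coordinate balls. A p.s.h.\ function is not identically $-\infty$ on any component.

\subsection{Bounded families}

A family of p.s.h.\ functions is called {\it bounded} if it is bounded in $L^1_{\rm loc}(W)$. This holds if the functions are uniformly bounded above and their suprema on a fixed compact subset of each component are bounded below.

A bounded family is relatively compact in $L^1_{\rm loc}$. On each compact set $E$, its members $u$ are uniformly bounded above and bounded in $W^{1,1}$, the currents $\ddc u$ have bounded mass, and $\int_Ee^{-\alpha u}\,\dd\!\vol\le C$ for some $\alpha,C>0$. The last estimate gives
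\begin{equation}\label{ball}
\sup_{B(a,r)}u\ge-C\log(1/r)\qquad\text{for }a\in E\text{ and }r\text{ small}.
\end{equation}

\subsection{Lelong numbers}

Let $\nu(u,x)$ be the Lelong number of $u$ at $x$. If $u_j\to u$ in $L^1_{\rm loc}$, then $\limsup\nu(u_j,x)\le\nu(u,x)$. By Siu's theorem \cite{Siu}, the set $\{\nu(u,\cdot)\ge t\}$ is analytic of dimension $<s$ for $t>0$.

We also use {\it Lelong's inequalities}, locally uniformly in $a$. A hypersurface through $a$ has volume at least $cr^{2s-2}$ in $B(a,r)$. The mass in $B(a,r)$ of a positive closed $(1,1)$-current is at most $Cr^{2s-2}$ times its mass in a fixed larger set.

\begin{lemma}\label{skoda}
Let $u_j\to u$ in $L^1_{\rm loc}$ be p.s.h.\ functions with $\nu(u,x)=0$, and let $\epsilon>0$. Then $x$ has a neighbourhood $O$ such that $\limsup\int_Oe^{-u_j/\epsilon}\,\dd\!\vol<\infty$.
\end{lemma}

\begin{proof}
Work in a chart centred at $x$. For $r$ small, $\sup_{|z|\le8r}u-\sup_{|z|\le r}u<\epsilon$. These suprema are continuous under $L^1_{\rm loc}$ convergence, so the same inequality holds for $u_j$ when $j$ is large. Let $a_j$ maximize $u_j$ on $\{|z|\le r\}$. The function $v_j=(u_j-u_j(a_j))/\epsilon$ vanishes at $a_j$ and is smaller than $1$ on the ball of centre $a_j$ and radius $7r$. By \cite[Theorem 4.4.5]{Ho}, the integral of $e^{-v_j}$ on the ball of half that radius is bounded independently of $j$. This ball contains $O=\{|z|<2r\}$, and $u_j(a_j)$ is bounded.
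\end{proof}

\section{Polynomial-like maps}

We first describe the Zariski closure of the Julia set and the regularity of $\mu$ on it. We then deduce the equidistribution theorems, and end with examples.

\subsection{Some definitions}

From now on $V$ is a connected Stein manifold of dimension $k$, embedded as a closed submanifold of $\C^N$. The open set $U\Subset V$ may be disconnected, and $f:U\to V$ is proper and holomorphic of degree $d\ge2$. Put $U_n:=f^{-n}(V)$ and $\K:=\bigcap U_n$. Let $\Cr$ be the critical set and $\PC:=\bigcup_{n\ge1}f^n(\Cr\cap U_n)$. Preimages are counted with multiplicity. The operator
$$\Lambda\varphi(x):=\frac1d\sum_{y\in f^{-1}(x)}\varphi(y)$$
preserves plurisubharmonicity, and $\la\mu_n^a,\varphi\ra=\Lambda^n\varphi(a)$.

We take three facts about $\mu$ from \cite[Th\'eor\`emes 2.3.1, 3.2.1, Lemme 3.2.2]{DS1}.
\begin{itemize}
\item[(D1)] The probability measure $\mu$ is carried by $\K$ and $f^*\mu=d\mu$. For $\varphi\in L^2(\mu)$ we have $\Lambda^n\varphi\to\la\mu,\varphi\ra$ in $L^2(\mu)$. In particular $\mu$ is ergodic.
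\item[(D2)] If $\varphi$ is smooth and p.s.h.\ on $V$, then $\Lambda^n\varphi\to\la\mu,\varphi\ra$ in $L^1_{\rm loc}(V)$. By Hartogs' lemma, $\sup_V\Lambda^n\varphi\to\la\mu,\varphi\ra$.
\item[(D3)] $\mu(\Cr)=0$. By (D1), it follows that $\mu(\PC)=0$.
\end{itemize}
The support $J$ of $\mu$ is the {\it Julia set}. It satisfies $f^{-1}(J)\subset J$.

If $F$ is holomorphic on $V$, so are the coefficients of $\prod_{y\in f^{-n}(x)}(T-F(y))$. Hence $\{x,\ f^{-n}(x)\subset X\}$ is analytic whenever $X$ is.

Fix an open set $V'$ with $U\Subset V'\Subset V$, and let $\|\varphi\|$ be the $\mathcal C^2$ norm on $V'$. Put $\rho(x):=|x|^2-\la\mu,|\cdot|^2\ra$ and $\omega:=\ddc\rho$. Choose $L\ge2$ such that $f$ is defined and $L$-Lipschitz on the $L^{-1}$-neighbourhood of $U_2$. Then
\begin{equation}\label{lip}
f^j\text{ is defined and $L^j$-Lipschitz on }B(y,L^{-j})\text{ for }y\in U_{j+1}.
\end{equation}
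The constants $C,c,\gamma>0$ and $\theta,\lambda\in(0,1)$ may change from line to line. They never depend on $n$ or on the test function.

\subsection{Zariski closure of the Julia set}

Let $Y$ be the smallest analytic subset of $V$ containing $J$.

\begin{theorem}\label{structure}
The set $Y$ is a submanifold of pure dimension $p\ge1$. It has finitely many components, each of positive measure. It contains $\K$, the set $f^{-1}(Y)$ is an open subset of $Y$, and
\begin{equation}\label{normal}
\dist(y,Y)\le Ce^{-cn}\dist(f^n(y),Y)\qquad\text{for }y\in U_{n+1}.
\end{equation}
\end{theorem}

The proof rests on a Schwarz lemma. For an ideal sheaf $\J$ on $V$, let $f^*\J$ be the ideal on $U$ generated by the germs $h\circ f$ with $h\in\J$.

\begin{lemma}\label{schwarz}
Let $\J$ be a coherent ideal sheaf on $V$ with zero set $Z\ne\emptyset$, such that $\J_{|U}\subset f^*\J$. Then every global section $h$ of $\J$ satisfies $\sup_{U_n}|h|\le Ce^{-cn}$ for $n\ge1$. In particular $\K\subset Z$.
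\end{lemma}

\begin{proof}
Fix $a\in Z$. There is $c>0$ such that $\sup_Uu\le-c$ for every p.s.h.\ function $u\le0$ on $V$ with $\nu(u,a)\ge1$. Otherwise a sequence of such functions would tend to $0$, by compactness and the maximum principle. This contradicts the semicontinuity of Lelong numbers.

Assume $h\not\equiv0$, and consider the p.s.h.\ functions $u_n(x):=\max_{y\in f^{-n}(x)}\log|h(y)|$ on $V$. Since $h$ is a section of $(f^n)^*\J$ on $U_n$, we have
\begin{equation}\label{pole}
u_n\le\log\dist(\cdot,Z)+O(1)
\end{equation}
near each point of $Z$, with a bound depending on $n$. So $\nu(u_n,a)\ge1$, and for $n\ge1$
$$\sup_{U_{n+1}}\log|h|=\sup_Uu_n\le\sup_Vu_n-c=\sup_{U_n}\log|h|-c.$$
This is the estimate. Global sections generate $\J$ because $V$ is Stein, so $\K\subset Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
We may assume $Y\ne V$. By minimality, each irreducible component of $Y$ contains a point of $J$ lying on no other component. So the components have positive measure and are finite in number. By (D3), the critical values of $f$ are nowhere dense in $Y$.

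The analytic set $\{x,\ f^{-1}(x)\subset Y\}$ contains $J$, hence $f^{-1}(Y)\subset Y$. Let $Y'$ be the union of the components of maximal dimension $p$. Then $f^{-1}(Y')$ has pure dimension $p$, so it lies in $Y'$. Ergodicity gives $\mu(Y')=1$, whence $Y'=Y$. A point of $Y\setminus\PC$ has $d^n$ distinct preimages under $f^n$, all in $Y$. Thus $Y$ is infinite and $p\ge1$.

Let $\I$ be the ideal sheaf of $Y$. We claim that $\I_{|U}\subset f^*\I$. Let $y\in U$ and $x=f(y)$. A finite map between manifolds of the same dimension is flat, so $\mathcal O_y$ is free over $\mathcal O_x$, with a basis $b_1,\dots,b_l$. Write a germ $\phi\in\I_y$ as $\sum(a_i\circ f)b_i$. Let $x'\in Y$ be a non-critical value close to $x$, and let $y_1,\dots,y_l$ be its preimages near $y$. They lie in $Y$, so $\phi(y_j)=0$. The matrix $(b_i(y_j))$ is invertible, so $a_i(x')=0$. Such points $x'$ are dense in $Y$ near $x$. Hence $a_i\in\I_x$, which proves the claim. Lemma \ref{schwarz} now gives $\K\subset Y$.

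Let $\J$ be generated by $\I$ and by the coefficients of the forms $\dd h_1\wedge\dots\wedge\dd h_{k-p}$ with $h_i\in\I$. Its zero set is the singular locus of $Y$. By the claim, each germ $h\in\I$ on $U$ can be written $\sum a_i\,(h'_i\circ f)$ with $h'_i\in\I$. Then $\dd h\equiv\sum a_if^*(\dd h'_i)$ modulo $f^*\I$. Taking exterior products gives $\J_{|U}\subset f^*\J$. If the singular locus were non-empty, it would contain $\K$ by Lemma \ref{schwarz}, against the minimality of $Y$. So $Y$ is smooth. The set $f^{-1}(Y)$, which is analytic of pure dimension $p$, is therefore open in $Y$.

Finally, choose sections $h_1,\dots,h_q$ generating $\I$ near $\overline U$. Then $\max|h_i|$ is comparable to $\dist(\cdot,Y)$ on $\overline U$. For each $h_i$, the functions $u_n$ of Lemma \ref{schwarz} satisfy $u_n\le C-cn$ on $V$, as well as \eqref{pole} with $Z=Y$. Take coordinates $(w,z)$ in which $Y=\{z=0\}$. The maximum principle, applied to $u_n-\log|z|$ on the discs $t\mapsto(w,tz)$, gives $u_n\le\log\dist(\cdot,Y)+C-cn$ on $\overline U$, with $C$ independent of $n$. This is \eqref{normal}.
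\end{proof}

Differentiating \eqref{normal} shows that, at each point of $f^{-n}(Y\cap U)$, the map induced by $\mathrm Df^n$ on the normal spaces of $Y$ has an inverse of norm at most $Ce^{-cn}$. This is what we mean by {\it normally repelling}.

The map $f:f^{-1}(Y)\to Y$ is a ramified covering of degree $d$. Its multiplicities are those of $f$, since the non-critical values of $f$ are dense in $Y$. So $\Lambda$ acts on the p.s.h.\ functions of $Y$.

\subsection{PLB measures}

\begin{theorem}\label{plb}
Let $u,v$ be p.s.h.\ functions on $Y\cap V'$ with $L^1$ norm at most $1$. Then they are $\mu$-integrable, and:
\begin{enumerate}
\item[{\rm 1.}] $\Lambda^nu\le\la\mu,u\ra+C\theta^n$ on $Y$ for $n\ge1$;
\item[{\rm 2.}] $|\la\mu,u-v\ra|\le C\|u-v\|_{L^1(Y\cap U)}^\gamma$;
\item[{\rm 3.}] $\mu\{u<-t-1\}\le\la\mu,\max(u,-t)-u\ra\le Ce^{-\gamma t}$ for $t\ge0$. In particular $\mu$ is moderate on $Y$.
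\end{enumerate}
\end{theorem}

\begin{corollary}\label{criterion}
The measure $\mu$ is PLB on $V$ if and only if $\K$ lies in no proper analytic subset of $V$. This is the case, for example, when $\K$ has an interior point.
\end{corollary}

\begin{proof}
If $\K$ lies in no proper analytic subset, then $Y=V$ and Theorem \ref{plb} applies. Otherwise a holomorphic function $h\not\equiv0$ vanishes on $\K$, and $\log|h|$ is not $\mu$-integrable.
\end{proof}

We prepare the proof of the theorem. Let $Y^i$ be the components of $Y$ and $m_i:=\mu(Y^i)>0$. The function $\Lambda1_{Y^j}$ is continuous with values in $d^{-1}\mathbb Z$, so it equals a constant $P_{ij}$ on $Y^i$. By (D1), $\sum_im_iP_{ij}=m_j$ and $(P^n)_{ij}\to m_j$. The convergence is exponential because $P$ is a finite matrix.

For $u$ p.s.h.\ and bounded above on $Y$, put
$$M(u):=\sum_im_i\sup_{Y^i}u,\qquad\Delta(u):=M(u)-M(\Lambda u).$$
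Define $\tilde u:=u-\sup_{Y^i}u$ on $Y^i$. Adding a locally constant function to $u$ does not change $M(u)-M(\Lambda^nu)$. On $Y^i$ we have $\Lambda u\le\sum_jP_{ij}\sup_{Y^j\cap U}u$. Therefore
$$\Delta(u)\ge-\sum_jm_j\sup_{Y^j\cap U}\tilde u\ge0.$$
So $\tilde u\in\Delta(u)\F$, where $\F$ is the compact family
$$\F:=\big\{u\text{ p.s.h.\ on }Y,\ u\le0,\ \sup\nolimits_{Y^j\cap\overline U}u\ge-1/m_j\text{ for all }j\big\}.$$

Fix a smooth probability measure $\sigma$ on $Y$, compactly supported in $Y\cap U$, with $\sigma(Y^i)=m_i$. Then
\begin{equation}\label{mean}
0\le M(u)-\la\sigma,u\ra=-\la\sigma,\tilde u\ra\le C\Delta(u).
\end{equation}
The measures $\sigma_n:=d^{-n}(f^n_{|Y})^*\sigma$ are carried by $Y\cap U$. By \eqref{lip}, there is $A>1$ such that $\sigma_n\le A^n\vol_Y$ for $n\ge1$.

They tend to $\mu$. Indeed, let $\varphi$ be smooth and p.s.h.\ on $V$. We have $\la\mu,\varphi\ra\le M(\Lambda^n\varphi)\le\sup_V\Lambda^n\varphi$. By (D2), $M(\Lambda^n\varphi)\to\la\mu,\varphi\ra$ and $\Delta(\Lambda^n\varphi)\to0$. Then \eqref{mean} gives $\la\sigma_n,\varphi\ra\to\la\mu,\varphi\ra$. Every test function is a difference of two such $\varphi$.

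From $t\le n\log A+A^{-n}e^t$ we get, for $u\le0$, $\epsilon>0$ and any Borel set $E\subset Y$,
\begin{equation}\label{young}
-\int_Eu\,\dd\sigma_n\le\epsilon\,\sigma_n(E)\,n\log A+\epsilon\int_Ee^{-u/\epsilon}\,\dd\!\vol_Y.
\end{equation}
Let $\alpha$ be an exponent of uniform integrability for $\F$ on $Y\cap\overline U$. Taking $\epsilon=1/\alpha$ gives
\begin{equation}\label{linear}
M(\Lambda^nu)\ge\la\sigma_n,u\ra\ge-Cn\qquad\text{for }u\in\F,\ n\ge1.
\end{equation}
The next two lemmas improve this to $o(n)$.

\begin{lemma}\label{nolelong}
If $u\in\F$, then $\nu(u,x)=0$ for $\mu$-almost every $x$.
\end{lemma}

\begin{proof}
Let $\phi:=\min(\nu(u,\cdot),1)$ and suppose $t:=\la\mu,\phi\ra>0$. Put $u_n:=\Lambda^nu$. For $x\in Y\setminus\PC$, all inverse branches of $f^n$ exist near $x$, so $\nu(u_n,x)\ge\Lambda^n\phi(x)$.

By \eqref{linear}, $\sum_{j<n}\Delta(u_j)\le Cn$. Hence $\Delta(u_n)$ is bounded along a subsequence. Along a further subsequence, $\tilde u_n$ converges to a p.s.h.\ function $v$ on $Y$, and $\Lambda^n\phi\to t$ almost everywhere by (D1). Thus $\nu(v,\cdot)\ge t$ almost everywhere. By Siu's theorem, $J$ lies in an analytic subset of $Y$ of dimension less than $p$. This contradicts the definition of $Y$.
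\end{proof}

\begin{lemma}\label{sublinear}
We have $\sup_{u\in\F}|\la\sigma_n,u\ra|=o(n)$.
\end{lemma}

\begin{proof}
By compactness it is enough to consider $n_j\to\infty$ and $u_j\to u$ in $\F$. Fix $\epsilon>0$. Lemmas \ref{nolelong} and \ref{skoda} give an open set $O\subset Y$ with $\mu(O)>1-\epsilon$ and $\limsup\int_Oe^{-u_j/\epsilon}<\infty$. Since $\sigma_n\to\mu$, we have $\limsup\sigma_{n_j}(Y\setminus O)\le\epsilon$. Apply \eqref{young} on $O$ with $\epsilon$, and on $(Y\cap\overline U)\setminus O$ with $1/\alpha$. We obtain
$$\limsup n_j^{-1}|\la\sigma_{n_j},u_j\ra|\le(\epsilon+\epsilon/\alpha)\log A,$$
and $\epsilon$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plb}]
By Lemma \ref{sublinear}, there is $n_0$ such that every p.s.h.\ function $u$ bounded above on $Y$ satisfies
$$\sum_{j<n_0}\Delta(\Lambda^ju)=-M(\Lambda^{n_0}\tilde u)\le-\la\sigma_{n_0},\tilde u\ra\le\frac{n_0}2\Delta(u).$$
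So each term of the sum is at most $n_0\Delta(u)$, and one term with $1\le j<n_0$ is at most $\Delta(u)/2$. Iterating gives $\Delta(\Lambda^nu)\le C\theta^n\Delta(u)$.

Now let $u$ be as in the theorem. Then $\Lambda u\le C$ on $Y$ and $M(\Lambda^2u)\ge\la\sigma_2,u\ra\ge-C$. So $\Delta(\Lambda u)\le C$, and $M(\Lambda^nu)$ decreases to a limit $\ell\ge-C$. Using \eqref{mean}, we get
\begin{equation}\label{rate}
|M(\Lambda^nu)-\ell|+|\la\sigma_n,u\ra-\ell|\le C\theta^n.
\end{equation}
As $u$ is upper semicontinuous and $\sigma_n\to\mu$, we have $\la\mu,u\ra\ge\ell$. On the other hand $\la\mu,u\ra=\la\mu,\Lambda^nu\ra\le M(\Lambda^nu)$. Hence $\la\mu,u\ra=\ell$.

The numbers $\sup_{Y^j}\Lambda^nu$ are bounded above and their weighted mean is bounded below, so they are bounded. On $Y^i$ we thus have
$$\Lambda^{n+n'}u\le\sum_j(P^{n'})_{ij}\sup_{Y^j}\Lambda^nu\le M(\Lambda^nu)+C\theta^{n'}.$$
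Taking $n'=n$ or $n+1$ proves 1.

By \eqref{rate}, $|\la\mu,u-v\ra|\le C\theta^n+A^n\|u-v\|_{L^1(Y\cap U)}$ for all $n\ge1$. Optimizing in $n$ proves 2. For 3, apply 2 to $u$ and $\max(u,-t)$. Their distance in $L^1(Y\cap U)$ is exponentially small in $t$, by the uniform integrability of $e^{-\alpha u}$.
\end{proof}

\subsection{Dynamical degrees and mixing}

The analytic set $f(\Cr)$ contains no component of $Y$. We can therefore fix a holomorphic function $H$ on $V$ which vanishes on $f(\Cr)$ and does not vanish identically on any component of $Y$. We normalize it so that $|H|\le1$ on $V'$ and $H$ is $1$-Lipschitz on $U$. By Theorem \ref{plb}, $\psi:=\log|H|$ is $\mu$-integrable.

\begin{theorem}\label{decay}
There are $C_0>0$ and $\theta<1$ with the following properties.
\begin{enumerate}
\item[{\rm 1.}] For $n\ge1$, the function $e_n:=C_0\theta^n-\Lambda^n\rho$ is positive on $V$, and
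$$|\Lambda^n\varphi-\la\mu,\varphi\ra|\le C\|\varphi\|\,e_n\qquad\text{for all }\varphi\in\mathcal C^2(V').$$
\item[{\rm 2.}] The families $\theta^{-n}\Lambda^n\rho$ and $\theta^{-n}(\Lambda^n\psi-\la\mu,\psi\ra)$ are bounded on $V$, and their restrictions are bounded on $Y$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{transfer}
Let $\varphi$ be p.s.h.\ on $V'$, with $|\varphi|\le1$, and $1$-Lipschitz on $U$. Then $\Lambda^n\varphi\le\la\mu,\varphi\ra+C\theta^n$ on $V$ for $n\ge1$.
\end{lemma}

\begin{proof}
By Theorem \ref{plb}, we may assume that $Y\ne V$ and that $n$ is large. Write $n=m+j$ with $j=\lfloor\epsilon n\rfloor$, for a small $\epsilon>0$ chosen below. Since $\Lambda^n\varphi\le\sup_{U_m}\Lambda^j\varphi$, it suffices to bound $\Lambda^j\varphi$ at a point $x\in U_m$.

Take finitely many charts $\{|w|<2,|z|<2\}\Subset U$ in which $Y=\{z=0\}$, such that the sets $\{|w|<1,|z|<1\}$ cover $\K$. They also cover $U_m$. So $x=(w_0,z_0)$ in one of them, and $|z_0|\le Ce^{-cm}$ by \eqref{normal}.

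Consider $w$ with $|w-w_0|<1$ and $(w,0)\notin\PC$. Call $y\in f^{-j}(w,0)$ {\it bad} if the real Jacobian of $f^j_{|Y}$ at $y$ is less than $1$. Let $b(w)$ be the number of bad points. By a change of variables, the integral of $b$ is at most $C\vol(Y\cap U)$.

If $y$ is not bad, the Jacobian of $f^j$ at $y$ is bounded below by a positive constant, because $Y$ is normally repelling. By \eqref{lip} and Cauchy's estimates, the first two derivatives of $f^j$ are $O(L^{2j})$ on a ball of radius $L^{-j}/2$ around $y$. The inverse function theorem then gives an $R^j$-Lipschitz inverse branch of $f^j$ on the ball of centre $(w,0)$ and radius $R^{-j}$, sending $(w,0)$ to $y$. Here $R>1$ is a constant.

Choose $\epsilon$ so that $R^je^{-cm}$ is exponentially small in $n$. Then these branches are defined at $(w,z_0)$, where they take distinct values. Therefore
$$\Lambda^j\varphi(w,z_0)\le\Lambda^j\varphi(w,0)+CR^je^{-cm}+2d^{-j}b(w).$$
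Average over $w$. Use the submean inequality on the left and Theorem \ref{plb} on the right. This gives $\Lambda^j\varphi(x)\le\la\mu,\varphi\ra+C(\theta^j+R^je^{-cm}+d^{-j})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
Lemma \ref{transfer} gives $\Lambda^n\rho\le C\theta^n$. Applied to the p.s.h.\ functions $C\|\varphi\|\rho\pm\varphi$, it gives 1.

For $0<t<1$, the function $\psi_t:=\max(\psi,\log t)$ is bounded by $1/t$ on $V'$ and is $(1/t)$-Lipschitz on $U$. By the lemma and point 3 of Theorem \ref{plb},
$$\Lambda^n\psi\le\Lambda^n\psi_t\le\la\mu,\psi\ra+Ct^\gamma+C\theta^n/t.$$
Take $t=\theta^{n/2}$ and increase $\theta$. For $n\ge1$, the functions in 2 are then uniformly bounded above and have zero $\mu$-integral. Hence their suprema on each $Y^i\cap\K$ are bounded below, which proves 2.
\end{proof}

We now keep $\theta$ fixed. Taking $\ddc$ in point 2, we see that $(f^n)_*\omega$ and $(f^n)_*[H=0]$ have mass $O(\theta^nd^n)$ on compact sets, both in $V$ and in $Y$.

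\begin{remark}
Conclusions 4(a) and 4(b) of the main theorem of \cite{DS1} follow at once. Since $\la\mu,e_n\ra=C_0\theta^n$, for bounded $\phi$ we have
$$|\la\mu,(\phi\circ f^n)\varphi\ra-\la\mu,\phi\ra\la\mu,\varphi\ra|\le C\theta^n\|\phi\|_\infty\|\varphi\|.$$
The mass estimates show that the dynamical degree $d_{k-1}$ of \cite{DS1} is at most $\theta d$, and that $\sum d^{-n}(f^n)_*[\Cr]$ converges. Under the latter condition, \cite[Th\'eor\`eme 3.6.1]{DS1} bounds the Lyapounov exponents of $\mu$ from below by $\frac12\log(d/d_{k-1})>0$.
\end{remark}

\subsection{Exceptional set}

\begin{theorem}\label{preimages}
There are $\lambda<1$ and an analytic set $\E_0\subset V$, possibly empty, with $f^{-1}(\E_0)\subset\E_0$ and $\mu(\E_0)=0$, such that the following hold. Put $\E_n:=f^n(\E_0\cap U_n)$ and $\E:=\bigcup\E_n$.
\begin{enumerate}
\item[{\rm 1.}] If $a\notin\E$, then $\mu_n^a\to\mu$. If $a\in\E$, no subsequence of $\mu_n^a$ tends to $\mu$.
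\item[{\rm 2.}] For $a$ in a compact subset of $V$, on which $C$ depends, and for $n\ge1$,
$$|\la\mu^a_n-\mu,\varphi\ra|\le C\lambda^n\Big(1+\log^+\frac1{\dist(a,\E_n)}\Big)\|\varphi\|.$$
\end{enumerate}
In particular, the convergence is exponential at every point outside $\overline\E$. It is uniform on $V$ if $\E_0=\emptyset$.
\end{theorem}

Fix $\tau$ with $\theta<\tau<1$. Put $H_j(x):=\prod_{y\in f^{-j}(x)}H(y)$, so that $\log|H_j|=d^j\Lambda^j\psi$. Let $X_m$ be the zero set of $H_0\cdots H_{m-1}$. It has measure zero because $\psi$ is $\mu$-integrable.

\begin{lemma}\label{branches}
There are $r_0\in(0,1/2)$ and $C_1>0$ with the following property. Let $W$ be $V$ or $Y$, and let $B(a,r)$ be a ball of $W$ disjoint from $X_m$, with $a\in U$ and $r\le r_0$. Then there are families $\B_j\subset\G_j$ of inverse branches $g:B(a,r/2)\to W$ of $f^j$ such that:
\begin{enumerate}
\item[{\rm 1.}] $\G_0=\{\mathrm{id}\}$, and $\G_{j+1}$ consists of the $d$ lifts by $f$ of each element of $\G_j\setminus\B_j$;
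\item[{\rm 2.}] $\B_j=\emptyset$ for $j<m$, and $\#\B_j\le C_1\tau^jd^j$ for all $j$;
\item[{\rm 3.}] $\sum_{g\in\G_j}\Lip(g_{|B(a,r/4)})^2\le C_1r^{-2}\tau^jd^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s=\dim W$ and $t_j:=\frac r2(1+\frac1{j+1})$. We construct $\G_j$ on $B(a,t_j)$ by induction. Let $\B_j$ be the set of $g\in\G_j$ such that $H\circ g$ has a zero in $B(a,t_{j+1})$. It is empty for $j<m$. On this simply connected ball, the other branches avoid $f(\Cr)$, so each of them has $d$ lifts.

For $g\in\B_j$, the divisor of $H\circ g$ has mass at least $c(t_j-t_{j+1})^{2s-2}$ in $B(a,t_j)$. The sum of these divisors is at most the divisor of $H_j$, whose mass in $B(a,r)$ is at most $Cr^{2s-2}\theta^jd^j$. Both bounds use Lelong's inequalities. Hence $\#\B_j\le C(j+2)^{4s}\theta^jd^j$, which gives 2.

Similarly $\sum_gg^*\omega\le(f^j)_*\omega$, so $\sum_g\int_{B(a,r/2)}\|\mathrm Dg\|^2\le Cr^{2s-2}\theta^jd^j$. The submean inequality gives 3.
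\end{proof}

By construction, for $x\in B(a,r/2)$ and any function $\phi$,
\begin{equation}\label{split}
\Lambda^n\phi(x)=d^{-n}\sum_{g\in\G_n}\phi(g(x))+\sum_{m\le j<n}d^{-j}\sum_{g\in\B_j}\Lambda^{n-j}\phi(g(x)).
\end{equation}

\begin{proof}[Proof of Theorem \ref{preimages}]
Fix $m\ge1$ with $\sum_{j\ge m}C_1\tau^{j/2}\le1/2$. Put $X:=X_m$ and
$$\E_0:=\{a\in V,\ f^{-i}(a)\subset X\text{ for all }i\ge0\}.$$
This set is analytic, has measure zero and contains its preimage. So the $\E_n$ increase. If $a\in\E_j$, then $\mu_n^a(\E_0)\ge d^{-j}$ for $n\ge j$, and every limit of $\mu_n^a$ charges $\E_0$. This proves the second half of 1.

Put $w_n:=\max(-\Lambda^n\rho,0)$. These functions are uniformly bounded on $U$. By Theorem \ref{decay}, it remains to estimate $w_n(a)$. Replacing $a$ by its preimages, we may assume $a\in U$.

\smallskip
{\it Points outside $X$.} Let $b\in U\setminus X$ and $r:=\min(r_0,\dist(b,X))$. Apply Lemma \ref{branches} to the ball $B(b,r)$ of $V$. By \eqref{ball} and Theorem \ref{decay}, there is $b'\in B(b,r/4)$ with $\Lambda^n\rho(b')\ge-C\tau^n\log(1/r)$.

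Compare the formulas \eqref{split} for $\phi=\rho$ at $b$ and at $b'$. The first terms differ by at most $C\tau^{n/2}$, by point 3 of the lemma and the Cauchy--Schwarz inequality. The second term at $b'$ is at most $\sum_{j<n}C\tau^j\tau^{n-j}\le C\tau^{n/2}$, because $\Lambda^l\rho\le C\tau^l$ everywhere. Therefore
\begin{equation}\label{renewal}
w_n(b)\le C\tau^{n/2}\log(1/r)+\sum_{m\le j<n}d^{-j}\sum_{g\in\B_j}w_{n-j}(g(b)).
\end{equation}

{\it Leaving $X$.} Let $F:=H_0\cdots H_{m-1}$. The set $\E_0$ is the common zero set of the non-leading coefficients of the polynomials $\prod_{b\in f^{-i}(a)}(T-F(b))$, $i\ge0$. On $V'$, those with $i\le\ell$ suffice, for some integer $\ell$. For $a\in U$, they are bounded by $C\max\min(1,\dist(b,X))$, the maximum being over $b\in f^{-i}(a)$ and $i\le\ell$. By \L ojasiewicz's inequality, each $a\in U\setminus\E_0$ thus has a preimage $b\in f^{-i}(a)\setminus X$, with $i\le\ell$, whose radius $r$ satisfies
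$$\log(1/r)\le C\big(1+\log^+(1/\dist(a,\E_0))\big).$$
For $n>\ell$ we have $w_n(a)\le\Lambda^iw_{n-i}(a)$. Apply \eqref{renewal} to the term given by $b$, and let $\sum'$ run over the $d^i-1$ other preimages. We get
\begin{equation}\label{recursion}
w_n(a)\le\frac1{d^i}\Big[{\sum}'w_{n-i}(y)+C\tau^{\frac{n-i}2}\log\frac1r+\sum_{m\le j<n-i}\frac1{d^j}\sum_{g\in\B_j}w_{n-i-j}(g(b))\Big].
\end{equation}

{\it Convergence.} Let $S:=\sup_{U\setminus\E}\limsup w_n$, which is finite. The preimages of a point outside $\E$ are outside $\E$. Let $n\to\infty$ in \eqref{recursion}, using $\sum_jd^{-j}\#\B_j\le1/2$. We find $S\le(1-d^{-\ell}/2)S$. So $S=0$, and 1 is proved.

\smallskip
{\it Speed.} Put $\eta_n(a):=1+n\log L+\log^+(1/\dist(a,\E_n))$. If $a\in U$ and $y\in f^{-j}(a)$ with $j\le n$, then \eqref{lip} gives $\min(1,\dist(a,\E_n))\le L^j\dist(y,\E_{n-j})$. Hence $\eta_{n-j}(y)\le\eta_n(a)$.

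Choose $\lambda\in[\tau^{1/2},1)$ with $\lambda^{-\ell}(1-d^{-\ell}/2)<1$. By the choice of $m$, we have $\sum_jd^{-j}\lambda^{-j}\#\B_j\le1/2$. We prove by induction that $w_n\le R\lambda^n\eta_n$ on $U$, for a large constant $R$. This is clear for $n\le\ell$, and it is vacuous on $\E_0$. In the other cases, \eqref{recursion} and the induction hypothesis give
$$w_n(a)\le\lambda^{n-i}\eta_n(a)\big[R(1-d^{-i})+C+Rd^{-i}/2\big]\le\lambda^{n-\ell}\eta_n(a)\big[R(1-d^{-\ell}/2)+C\big].$$
This is at most $R\lambda^n\eta_n(a)$ when $R$ is large. Increasing $\lambda$ absorbs the term $n\log L$, and 2 follows.
\end{proof}

\subsection{Repelling periodic points}

Let $\mathcal P_n$ be the set of fixed points of $f^n$. It is a compact analytic set in a Stein manifold, so it is finite. Let $\mathcal R_n\subset\mathcal P_n$ consist of the repelling points that belong to $J$.

\begin{theorem}\label{periodic}
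There is $\lambda<1$ such that $\mathcal P_n$ has $d^n(1+O(\lambda^n))$ points. Moreover, for every set $\mathcal A_n$ with $\mathcal R_n\subset\mathcal A_n\subset\mathcal P_n$,
$$\Big|\frac1{d^n}\sum_{y\in\mathcal A_n}\varphi(y)-\la\mu,\varphi\ra\Big|\le C\lambda^n\|\varphi\|.$$
Points may be counted with or without multiplicity.
\end{theorem}

\begin{lemma}\label{count}
Counted with multiplicity, $\mathcal P_n$ has $d^n(1+O(\theta^{n/2}))$ points.
\end{lemma}

\begin{proof}
Let $\Gamma:=\{(f^n(y),y),\ y\in U_n\}$. It is a closed submanifold of $V\times V$, proper over the first factor. We denote the points of $V\times V$ by $(x,y)$. For $O\Subset V$ put
$$I_l(O):=\int_{\Gamma\cap(O\times V)}\omega(y)^l\wedge\omega(x)^{k-l}.$$
We have $I_0(O)=O(d^n)$, and $I_1(O)=O(\theta^nd^n)$ by Theorem \ref{decay}. Let $O\Subset O'\Subset V$, and let $\chi\ge0$ be a cut-off function supported in $O'$ and equal to $1$ on $O$. As $\rho(y)$ is bounded on $\Gamma$, Stokes' formula gives for $l\ge2$
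$$I_l(O)\le\int_\Gamma\rho(y)\,\ddc\chi(x)\wedge\omega(y)^{l-1}\wedge\omega(x)^{k-l}\le CI_{l-1}(O').$$
So $I_l(V')=O(\theta^nd^n)$ for all $l\ge1$.

Let $\Theta$ be a Thom form of the diagonal \cite[\S6]{BT}, that is, a smooth closed $2k$-form Poincar\'e dual to it. Choose its support so close to the diagonal that it meets $V\times\overline U$ in a compact subset of $V'\times\overline U$. The number we want is the intersection number $\int_\Gamma\Theta$.

Write $\Theta=\kappa(x,y)\,\omega(x)^k+\Theta'$, where each term of $\Theta'$ contains a differential of $y$ or $\bar y$. By the Cauchy--Schwarz inequality, $|\int_\Gamma\Theta'|$ is bounded by a finite sum of terms $C(I_l(V')I_{l'}(V'))^{1/2}$ with $(l,l')\ne(0,0)$. So it is $O(\theta^{n/2}d^n)$.

Each $V\times\{y\}$ meets the diagonal once, so $\int_{V'}\kappa(x,y)\,\omega(x)^k=1$ for $y\in U$. Theorem \ref{decay} then gives
$$\frac1{d^n}\int_\Gamma\kappa\,\omega(x)^k=\int_{V'}\Lambda^n[\kappa(x,\cdot)](x)\,\omega(x)^k=1+O\Big(\int_{V'}e_n\,\omega^k\Big)=1+O(\theta^n).\qedhere$$
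\end{proof}

\begin{lemma}\label{tube}
For $m\ge1$ and $r$ small, $\mu\{x,\ \dist(x,X_m\cap Y)\le r\}\le Cd^mr^\gamma$.
\end{lemma}

\begin{proof}
By the Docquier--Grauert theorem \cite{GR}, there is a holomorphic retraction $\pi$ of a neighbourhood of $Y$ in $\C^N$ onto $Y$. Let $v:=\Lambda^j\psi$ on $Y$. It stays in a bounded family as $j$ varies.

Let $v_r(x)$ be the mean of $v\circ\pi$ on the sphere of $\C^N$ of centre $x$ and radius $2r$. Then $v_r$ is p.s.h.\ on $Y\cap V'$, has bounded $L^1$ norm, and $v_r\ge v$. The $W^{1,1}$ bound on $v$ gives $\|v_r-v\|_{L^1(Y\cap U)}\le Cr$. By Theorem \ref{plb}, $\la\mu,v_r-v\ra\le Cr^\gamma$.

Suppose that $x\in\K$ is within distance $r$ of a zero of $H_j$ in $Y$. Jensen's formula for $H_j\circ\pi$ and Lelong's inequality give $v_r(x)-v(x)\ge cd^{-j}$. These points therefore have measure at most $Cd^jr^\gamma$. Now sum over $j<m$.
\end{proof}

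\begin{proof}[Proof of Theorem \ref{periodic}]
It is enough to prove, for $n$ large, $\varphi\ge0$ and $\|\varphi\|\le1$, that
\begin{equation}\label{lower}
d^{-n}\sum_{y\in\mathcal R_n}\varphi(y)\ge\la\mu,\varphi\ra-C\lambda^n.
\end{equation}
Indeed, the upper bound for $\mathcal P_n$ then follows from Lemma \ref{count} and from \eqref{lower} applied to a multiple of $1-\varphi$.

Put $r:=\tau^{n/(16k+24)}$ and $m:=\lfloor\epsilon n\rfloor$, with $\epsilon>0$ so small that $d^mr^\gamma\le r^{\gamma/2}$. Choose $O(r^{-2k})$ points $a_i\in J$ and smooth functions $0\le\chi_i\le1$, supported within distance less than $r$ of $a_i$, with $\sum\chi_i=1$ on $J$. We can take their derivatives of order $l\le2$ to be $O(r^{-l})$.

All balls below are balls of $Y$. Call $i$ {\it good} if $B(a_i,16r)\cap X_m=\emptyset$. By Lemma \ref{tube}, the sum of $\la\mu,\chi_i\ra$ over the other indices is $O(r^{\gamma/2})$.

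Fix a good $i$, put $\phi:=\chi_i\varphi$, and apply Lemma \ref{branches} to $B(a_i,16r)$. By \eqref{ball}, there is $x\in B(a_i,r)$ with $e_n(x)\le C\tau^n\log(1/r)$. Write $n=n_1+n_2$ with $n_1=\lfloor n/2\rfloor$. We use three facts:
\begin{itemize}
\item the branches stopped after time $n_1$ have total weight $O(\tau^{n_1})$;
\item $d^{-n_1}\#\G_{n_1}\ge1-C\tau^m$;
\item $\Lambda^{n_2}\phi\ge\la\mu,\phi\ra-Cr^{-2}e_{n_2}$, with $e_{n_2}>0$ and $\Lambda^{n_1}e_{n_2}\le e_n+C\tau^{n_2}$.
\end{itemize}
They give
\begin{align*}
d^{-n}\sum_{g\in\G_n}\phi(g(x))&\ge d^{-n_1}\sum_{g\in\G_{n_1}}\Lambda^{n_2}\phi(g(x))-C\tau^{n_1}\\
&\ge(1-C\tau^m)\la\mu,\phi\ra-Cr^{-2}\Lambda^{n_1}e_{n_2}(x)-C\tau^{n_1}\\
&\ge(1-C\tau^m)\la\mu,\phi\ra-Cr^{-3}\tau^{n/2}.
\end{align*}

Discard the $g\in\G_n$ whose Lipschitz constant on $B(a_i,4r)$ exceeds $\tau^{n/4}$. By point 3 of Lemma \ref{branches}, there are at most $Cr^{-2}\tau^{n/2}d^n$ of them.

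Let $g$ be a remaining branch with $\phi(g(x))\ne0$. Then $g(x)\in B(a_i,r)$, so $g$ is a contraction of the closed ball $\overline B(a_i,2r)$ into itself. Its fixed point $y_g$ is fixed by $f^n$. It lies in $J$, being the limit of the points $g^l(a_i)\in J$. It is repelling along $Y$ because $g$ contracts, and in the normal directions by Theorem \ref{structure}. So $y_g\in\mathcal R_n$.

Distinct branches give distinct fixed points. Also $|y_g-g(x)|\le3r\tau^{n/4}$, so $|\phi(y_g)-\phi(g(x))|\le C\tau^{n/4}$. Altogether
$$d^{-n}\sum_{y\in\mathcal R_n}\phi(y)\ge(1-C\tau^m)\la\mu,\phi\ra-Cr^{-3}\tau^{n/4}.$$
Summing over the good indices gives \eqref{lower}, with an error $C(\tau^m+r^{\gamma/2}+\tau^{n/8})$.
\end{proof}

\subsection{Examples and remarks}

The first result shows that neither the orbit of $\E_0$ nor the logarithmic factor can be removed from Theorem \ref{preimages}.

\begin{theorem}\label{counterexample}
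There is a polynomial-like map of degree $3$ onto the unit bidisc $V$ of $\C^2$ with the following properties.
\begin{enumerate}
\item[{\rm 1.}] Its equilibrium measure is PLB.
\item[{\rm 2.}] Its exceptional set $\E$ is not closed, and lies in no proper analytic subset of $V$.
\item[{\rm 3.}] For every sequence $\epsilon_n\to0$ there is $a\notin\E$ such that $|\la\mu_n^a-\mu,\rho\ra|>\epsilon_n$ for infinitely many $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\beta\in\mathbb R$ such that the points $e^{i2^n\beta}$ are dense in the unit circle, and put $\xi:=e^{i\beta}/16$. With $s:=2+w$, define on $V$
$$\iota(z,w):=\Big(\frac{s^2z(z-\xi)}{100},\ \frac12+\frac{s(z-\xi/2)}{100}\Big).$$
We have $[s(z-\xi/2)]^2-s^2z(z-\xi)=\xi^2s^2/4$ and $\operatorname{Re}s>0$. So $\iota(z,w)$ determines $s$, and then $z$. Thus $\iota$ is a biholomorphism onto an open set $U''\subset\{|z|<1/10,\ |w-1/2|<1/10\}$.

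Let $U':=\{|z|<1/4,\ |w|<1/4\}$ and $U:=U'\sqcup U''$. Define
$$f(z,w):=(16z^2,4w)\ \text{ on }U',\qquad f:=\iota^{-1}\ \text{ on }U''.$$
This is a polynomial-like map of degree $3$.

1. The set $\K$ contains the disc $\{|z|\le1/16,\ w=0\}$. It also contains the point $(0,w_0):=\iota(0,0)$, with $w_0\ne0$, and hence the points $(0,4^{-j}w_0)$. No smooth curve contains both this disc and this sequence. So $Y=V$ by Theorem \ref{structure}, and $\mu$ is PLB by Corollary \ref{criterion}.

2. Let $D_t:=V\cap\{z=t\}$. The disc $D_0$ is the set of critical values, so $\mu(D_0)=0$. Moreover $f^{-1}(D_0)\subset D_0$. Hence $D_0\subset\E$.

By Theorem \ref{preimages}, a point with a preimage in $\E$ belongs to $\E$. Since $\iota(D_\xi)\subset D_0$, we get $D_\xi\subset\E$. Since $f(D_t\cap U')=D_{16t^2}$ for $|t|<1/4$, the set $\E$ contains all the discs $D_t$ with $t=e^{i2^n\beta}/16$.

These discs are dense in the real hypersurface $\Sigma:=V\cap\{|z|=1/16\}$. A proper analytic set is nowhere dense in $\Sigma$, so it cannot contain $\E$. For the same reason $\E=\bigcup\E_n$ is meagre in $\Sigma$, so it is not closed.

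3. For $a\in\E$ we have $\liminf|\Lambda^n\rho(a)|>0$. Otherwise Theorem \ref{decay} would give a subsequence of $\mu^a_n$ tending to $\mu$. So, for each $q$, the open subset
$$\{a\in\Sigma,\ |\Lambda^n\rho(a)|>\epsilon_n\text{ for some }n\ge q\}$$
of $\Sigma$ contains $\E\cap\Sigma$ and is dense. By Baire's theorem, the intersection of these sets contains a point outside the meagre set $\E$.
\end{proof}

\begin{example}
Corollary \ref{criterion} is easy to apply. Let $f(z,w)=(bz+w,w^2)$ with $|b|>1$, a member of the family in \cite[Exemple 3.10.3]{DS1}. It is polynomial-like over a bidisc $\{|z|<R,\ |w|<2\}$ with $R$ large. The set $\K$ is the graph of $h(w)=-\sum_{j\ge1}b^{-j}w^{2^{j-1}}$ over the closed unit disc.

If $Y$ were a curve, it would be smooth, and $h$ would extend holomorphically across some point of the unit circle. Hadamard's gap theorem excludes this. So $\mu$ is PLB, and even moderate. For $(z,w)\mapsto(bz,w^2)$, on the other hand, $Y=\{z=0\}$ and $\mu$ is not PLB.
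\end{example}

\begin{remark}
The rates $\theta$ and $\lambda$ are obtained by compactness, and we do not determine their best values. There is no rate for preimages depending only on $k$ and $d$: for $(z,w)\mapsto(bz,w^2)$ we have $\Lambda^nz=b^{-n}z$, and $|b|$ can be arbitrarily close to $1$. We have used throughout that $V$ is Stein, as in the main theorem of \cite{DS1}. The more general S-convex manifolds considered there are not covered.
\end{remark}

\end{document}
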